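\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\op}[1]{\textsc{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\own}{\operatorname{own}}
\newcommand{\host}{\operatorname{host}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Inverse-Ackermann Insertion for Fully Dynamic Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fully dynamic graph connectivity is shown to admit \op{Insert} in
$O(\alpha(n))$ expected amortized time, together with polylogarithmic
\op{Delete} and optimal $O(\log n/\log\log n)$ queries. The logarithmic
lower bound on updates can therefore be borne by the deletions alone.
\end{abstract}

\section{Introduction}

\begin{figure}
\begin{center}\small
\begin{tabular}{cl||ccc}
&& \op{Insert} & \op{Delete} & \op{Connected}\\ \hline\hline
1975 & Union--find \cite{T75} & $O(\alpha(n))$ & Not supported & $O(\alpha(n))$\\
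1995 & Henzinger and King \cite{HK} & $O(\log^3 n)$ & Same & $O(\log n/\log\log n)$\\
1998 & Holm et al.\ \cite{HLT} & $O(\log^2 n)$ & Same & $O(\log n/\log\log n)$\\
2004 & Lower bound \cite{PD} & $\log^{O(1)}n$ & Same & $\Omega(\log n/\log\log n)$\\
2011 & Lower bound \cite{PT} & $o(\log n)$ & Same & $\ge n^{1-o(1)}$\\
2013 & Wulff-Nilsen \cite{WN} & $O(\log^2 n/\log\log n)$ & Same & $O(\log n/\log\log n)$\\
2017 & Huang et al.\ \cite{HHKPT} & $O(\log n(\log\log n)^2)$ & Same & $O(\log n/\log\log\log n)$\\
2026 & This paper & $O(\alpha(n))$ & $\log^{O(1)}n$ & $O(\log n/\log\log n)$
\end{tabular}
\end{center}
\caption{Bounds for dynamic connectivity. Update times are amortized, and
are expectations for the randomized structures. A lower-bound row gives
the query time that is forced when both kinds of update meet the bound
shown.}
\label{f:table}
\end{figure}

A fully dynamic connectivity structure maintains a simple undirected graph
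$G$ on $n$ vertices, initially without edges, under these operations:

\begin{itemize}
\item $e=\op{Insert}(u,v)$: Adds the edge $uv$ and returns a handle $e$ to it.
\item $\op{Delete}(e)$: Removes the edge with handle $e$.
\item $\op{Connected}(u,v)$: Reports whether some path joins $u$ to $v$.
\end{itemize}

Without deletions the problem is solved by union--find, and an insertion
costs $O(\alpha(n))$ amortized time, where $\alpha$ is the inverse Ackermann
function \cite{T75}. With deletions, thirty years of work have brought the
amortized update time down to $O(\log n(\log\log n)^2)$ \cite{HHKPT}; see
Figure~\ref{f:table}. Polylogarithmic worst-case bounds are also known
\cite{KKM,MPY}. In all of these fully dynamic structures the bound for an
insertion is at least logarithmic, even if the edge is never deleted.

P\v{a}tra\c{s}cu and Thorup \cite{PT} proved that some update has to be this
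slow. If insertions and deletions both take $o(\log n)$ amortized time, then
queries take $n^{1-o(1)}$ time. Their hard sequences, however, delete about
as many edges as they insert, so the proof does not say which of the two
updates must pay. It leaves open whether \op{Insert} can take $o(\log n)$
time while \op{Delete} and \op{Connected} stay polylogarithmic. We know of no
published structure that achieves this.

We show that it can be done, and that insertions can be as cheap as they are
in union--find. A sequence with $m$ insertions and $d$ deletions takes
expected update time
\[
O\big(n+m\,\alpha(m+n,n)+d\log^{47}n\big).
\]
In particular \op{Insert} takes constant amortized time once $m\ge n\log^*n$.
Queries are always answered correctly, in $O(\log n/\log\log n)$ worst-case
time. This is optimal for any structure with polylogarithmic updates, by the
cell-probe trade-off $t_q\log(t_u/t_q)=\Omega(\log n)$ of
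P\v{a}tra\c{s}cu and Demaine \cite{PD}. Amortization cannot be avoided, since
worst-case insertion time $o(\log n/\log\log n)$ forces query time
$n^{1-o(1)}$ even without deletions \cite{PT}.

The analysis rests on the idea with which Iacono \cite{I} proved that pairing
heaps have constant amortized \op{Insert} and \op{Meld}. He fixes the whole
operation sequence, colors an item white if it will be removed and black if
it will stay, and lets the potential function depend on these colors. The
structure itself never learns them. (Sinnamon and Tarjan \cite{ST} have since
applied the idea to other heaps.) We color edges in the same way. A white
edge can bill a polylogarithmic cost to its deletion, so the difficulty lies
with the black edges.

Most black edges are redundant when they arrive, but a connectivity query to
confirm this is too slow. We use a one-sided test instead. Nodes carry
labels that spread along a small sample of the edges, and an edge whose ends
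have the same label is set aside in constant time. One part of the potential
shows that the labels usually agree. The other part, defined by the colors,
shows that they usually arrived along black edges only, in which case the
edge is never needed.

The closest earlier work is that of Aamand et al.\ \cite{AKLPRT}, who build
on Thorup's sampled certificates \cite{T99}. They give a Monte Carlo
structure that handles any sequence of deletions from an $m$-edge graph in
$O(m+n\log^7n)$ total time. Their deletions are much cheaper than ours on
non-sparse graphs, but the whole graph must be given in advance. Several of
our ingredients are also borrowed. Averaging along edges is gossip
\cite{BGPS}, here with a restart as in PageRank. Entropy was used to measure
the progress of averaging by Khandekar et al.\ \cite{KKOV}. Weights of the
form $1/U$ come from priority sampling \cite{DLT}, and shared randomness that
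makes similar distributions choose the same label comes from min-hashing
\cite{B}. The reduction to degree three and the grouping into small pieces
follow Frederickson \cite{F} and Gabow and Tarjan \cite{GT}.

The result has limits. The exponent $47$ has not been optimized, nor has the
space, and we do not prove that the factor $\alpha$ is necessary. The time
bound assumes that the operations do not depend on the random choices of the
structure. They may depend on the answers to queries, because those are
determined by the input.

\section{The Data Structure}

We use a word RAM with $\Theta(\log n)$-bit words, standard arithmetic, and
uniformly random words. Let $\lambda\ge16$ be a power of two with
$\lambda=\Theta(\log n)$; it is fixed in Section~\ref{s:final}. Two known
structures serve as components.

\begin{description}
\item[The base \cite{HLT}.] On at most $2^\lambda$ nodes, starting without
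edges, connectivity can be maintained deterministically in $O(\lambda^2)$
amortized time per update and $O(\lambda/\log\lambda)$ worst-case time per
query. That structure needs only an upper bound on the number of nodes, so an
isolated node can be added in $O(\lambda)$ time. Parallel edges are handled by
counters kept in a balanced search tree.
\item[Union--find \cite{T75}.] With union by rank and path compression, $n$
unions and $f$ finds take $O(n+f\alpha(f+n,n))$ time. A set with $s$ elements
has depth at most $\log_2 s$.
\end{description}

Two layers sit on top of the base. The \emph{filter} makes insertions cheap,
at a polylogarithmic price for each node. The \emph{pieces} reduce the number
of nodes.

\subsection{The filter}

The filter maintains a loopless multigraph $\Gamma$, initially empty, under
\op{Make-Node}, \op{Insert}, \op{Delete} and \op{Connected}. An edge of
$\Gamma$ is either \emph{active}, which means that it is stored in the base,
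or \emph{asleep}. Queries are passed to the base. Set
\[
\varepsilon=\lambda^{-7},\qquad T=\lambda^{10},\qquad A=\lambda^{11},\qquad
K=4^\lambda .
\]
Every node and every inserted edge is a \emph{source}, and we assume that
there are at most $2^\lambda$ sources in all. Sources are ordered by time of
creation. Each source $r$ has an independent uniform number
$U_r\in\{1/K,2/K,\dots,1\}$, and we write $W_r=A/U_r$.

Every node points to a \emph{table}, which is a list of \emph{records} sorted
by source, with at most one record per source. Besides its source, a record
has a positive integer \emph{weight}, possibly a \emph{parent} record in an
earlier table, a list of its children, and a list of sleeping edges. It is
either \emph{live} or \emph{dead}. Weights never change, and old tables are
kept. A weight fits in $O(1)$ words.

A source is \emph{heavy} in a table if it has a record there of weight at
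least $T$. The \emph{leader} of a table is the record of its earliest heavy
source, if there is one. It is computed when the table is made. The leader of
a node is the leader of the table it points to.

\paragraph{\op{Make-Node}.} Add a node $v$ to the base. Its table has one live
record, with source $v$, weight $\lfloor W_v\rfloor$, and no parent.

\paragraph{\op{Insert}$(u,v)$.} The new edge $e$ is \emph{sampled} with
probability $1/A$, independently of everything else.

If $e$ is not sampled, look at the leaders of $u$ and $v$. If both exist, are
live, and have the same source, put $e$ to sleep and enter it in the lists of
both. Otherwise activate $e$.

If $e$ is sampled, activate it and make a new table. For each source $r$ that
occurs in the table of $u$ or of $v$, let $a$ and $b$ be its weights in these
tables, with $0$ for a missing record. If
\[
z=\lfloor(1-\varepsilon)(a+b)/2\rfloor
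\]
is positive, the new table gets a record with source $r$ and weight $z$. Its
parent is the record of $r$ at $u$ with probability $a/(a+b)$, and the record
of $r$ at $v$ otherwise. It starts out live exactly if its parent is live.
Finally, append a live record with source $e$, weight
$\lfloor\varepsilon W_e\rfloor$, and no parent. Both $u$ and $v$ now point to
the new table.

\paragraph{\op{Delete}$(e)$.} Remove $e$ from the base or from its lists. If
$e$ was sampled, kill the live records in the table that $e$ made, and all
their live descendants. Each edge sleeping on a killed record is taken off its
lists and activated. An active edge never goes back to sleep.

\begin{lemma}\label{l:correct}
The ends of a sleeping edge are connected by active edges. Hence the filter
answers every query correctly.
\end{lemma}

\begin{proof}
The \emph{home} of a source is the source itself if it is a node, and its
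first endpoint if it is an edge. Suppose a live record of source $r$ lies in a
table to which node $y$ points or has pointed. We claim that $y$ is joined to
the home of $r$ by sampled edges that are still present.

Use induction on the order in which the tables were made. If the table comes
from \op{Make-Node}, then $y$ is the home. Otherwise it was made by a sampled
edge $e=uv$ with $y\in\{u,v\}$, and $e$ is present because the record is live.
Either $r=e$, whose home is $u$, or the record has a live parent in an earlier
table of $u$ or $v$. In both cases the claim follows.

A sleeping edge is listed at two live records with the same source, one from a
table of each end. Both ends are therefore joined to the home of that source
by sampled edges, and these are active.
\end{proof}

\subsection{The pieces}\label{s:pieces}

Each insertion into $G$ creates a new \emph{port} for each of its endpoints.
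A new port is first joined to the previous port of the same vertex, if there
is one, and then the inserted edge joins the two new ports. The resulting
graph $G^*$ has maximum degree three, and a deletion in $G$ deletes one edge
of $G^*$. Two distinct vertices are connected in $G$ exactly if both have
ports and their latest ports are connected in $G^*$.

Let $B=\lambda^{18}$. The ports are partitioned into \emph{pieces}. A piece
may be marked \emph{full}, and it may have one \emph{anchor} edge. A piece
that is not full and has no anchor is \emph{free}. Each edge of $G^*$ is an
\emph{inner} edge of one piece, the anchor of one piece, or an \emph{outer}
edge. We keep four invariants, in which $\Gamma$ is the graph held by the
filter.

\begin{enumerate}
\item A piece contains both ends of its inner edges and is connected by them.
It has fewer than $2B$ ports, and fewer than $B$ unless it is full.
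\item A free piece is a component of $G^*$ and meets no outer edge.
\item A full piece $P$ has a node $\own(P)$ of $\Gamma$ to itself. The anchor
of a piece $P$ joins it to another piece $S$, which is full, and then
$\host(P)=\own(S)$. A full piece without an anchor has $\host(P)=\own(P)$.
\item For each outer edge, $\Gamma$ has an \emph{image}, which is an edge
between the hosts of the pieces at its ends. The image is omitted if these
hosts coincide. For each full piece $P$ with an anchor, $\Gamma$ has a
\emph{bridge} between $\own(P)$ and $\host(P)$. It has no other edges.
\end{enumerate}

A new port is a free piece. An edge of $G^*$ from piece $P$ to piece $Q$ is
inserted as follows, exchanging $P$ and $Q$ if necessary.

\begin{description}
\item[Case 1:] $P=Q$. The edge is inner.
\item[Case 2:] $P\ne Q$ and neither is free. The edge is outer, and its image
is inserted.
\item[Case 3:] $P$ is free and $Q$ is full. The edge becomes the anchor of $P$.
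\item[Case 4:] $P\neq Q$, $P$ is free and $Q$ is not full. The edge is inner
and the pieces are merged, keeping the anchor of $Q$ if it has one. If the
result has at least $B$ ports, it becomes full and gets a new node, and a
bridge if it has an anchor.
\end{description}

No existing host changes in these cases, and the invariants are preserved.

To delete an outer edge, delete its image. To delete an inner edge or the
anchor of $P$, we \emph{shatter} $P$. Let $\mathcal Q$ be the set of pieces
whose anchors lead to $P$.

\begin{enumerate}
\item[(a)] Delete from $\Gamma$ the bridges of $P$ and of the members of
$\mathcal Q$, and the images of all outer edges that meet these pieces.
\item[(b)] Remove the deleted edge. Reclassify as outer the remaining inner
edges of $P$ and the remaining anchors of $P$ and of the members of
$\mathcal Q$.
\item[(c)] Make each port of $P$ a full piece with a new node. Make each
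member of $\mathcal Q$ full, giving it a node if it has none.
\item[(d)] Insert the images of all outer edges that meet the pieces of
step~(c).
\end{enumerate}

The old node of $P$, if it had one, is left isolated. The other pieces keep
their hosts, because the members of $\mathcal Q$ keep any nodes they had. The
invariants therefore hold again.

A query answers yes if its two ports lie in the same piece. If they do not,
and one of the pieces is free, it answers no. Otherwise it asks the filter
about the two hosts.

\begin{lemma}\label{l:pieces}
Two pieces that are not free are connected in $G^*$ if and only if their hosts
are connected in $\Gamma$.
\end{lemma}

\begin{proof}
A path between the pieces meets no free piece, by invariant~2. Along an inner
edge the host does not change. Along an outer edge it stays the same or moves
along the image. An anchor leading to $S$ has hosts $\own(S)$ and $\host(S)$
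at its ends, and these are equal or joined by a bridge. So the hosts are
connected.

Conversely, each piece that is not free is connected in $G^*$ to the piece
that owns its host. By invariant~4, each edge of $\Gamma$ then joins two nodes
whose owners are connected in $G^*$. A path between the hosts thus gives a
path between the pieces.
\end{proof}

\section{Main Result}

\subsection{Overview}

\begin{theorem}\label{t:main}
There is a Las Vegas structure for fully dynamic connectivity on $n$ vertices
that executes any fixed sequence with $m$ insertions and $d$ deletions in
expected total update time $O(n+m\,\alpha(m+n,n)+d\log^{47}n)$. Each query
takes $O(\log n/\log\log n)$ time in the worst case.
\end{theorem}

Most of the work is in the analysis of the filter.

\begin{theorem}\label{t:filter}
On any fixed sequence that makes $N$ nodes, inserts $M$ edges and deletes $D$
edges, where $N+M\le2^\lambda$, the filter has expected total update time
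$O(M+N\lambda^{18}+D\lambda^{11})$.
\end{theorem}

Fix such a sequence of updates $X=x_1,\dots,x_s$. An edge is \emph{white} if
$X$ deletes it and \emph{black} otherwise, so there are $D$ white edges. The
quantity to control is the number of edges that reach the base. Accordingly,
the \emph{actual cost} $a_i$ is $1$ if $x_i$ inserts an edge that is active at
some time, and $0$ otherwise. The \emph{amortized cost} $\hat a_i$ is
$4\lambda^{16}$ for a \op{Make-Node}, $13\lambda^{-2}$ for the \op{Insert} of
a black edge, $5\lambda^9$ for the \op{Insert} of a white edge, and $0$ for a
\op{Delete}. We use the potential method in the following form, which is
proved by summing over $i$.

\begin{lemma}\label{l:method}
Let $\Phi_0,\dots,\Phi_s$ be bounded random variables with $\Phi_s\ge\Phi_0$.
If $\E[a_i+\Phi_i-\Phi_{i-1}]\le\hat a_i$ for every $i$, then
$\E\sum_i a_i\le\sum_i\hat a_i$.
\end{lemma}

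Section~\ref{s:pot} defines the potential, and
Sections~\ref{s:loss}--\ref{s:insert} verify the hypotheses of this lemma.
One estimate needed for \op{Insert} is postponed to Section~\ref{s:agree}.
Sections~\ref{s:time} and~\ref{s:final} then derive the two theorems.

\subsection{The potential function}\label{s:pot}

Records inherit colors from the edges. A record is \emph{white} if its table
was made by a white edge or its parent is white. All other records are
\emph{black}. A black record is live from its creation to the end of $X$. Let
$w_v$ be the total weight of the white records, live or dead, in the current
table of node $v$.

We also give each node $v$ a probability distribution $\mu_v$ on the sources.
Write $\delta_r$ for the point mass at $r$. A new node has $\mu_v=\delta_v$.
When a sampled edge $e=uv$ is inserted, both $\mu_u$ and $\mu_v$ are replaced
by
\[
(1-\varepsilon)\,\frac{\mu_u+\mu_v}{2}+\varepsilon\,\delta_e .
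\]
These distributions are determined by $X$ and by which edges are sampled. They
are thus independent of the numbers $U_r$. A table is a rounded and rescaled
copy of a distribution, in the following sense.

\begin{lemma}\label{l:round}
Let $z_v(r)$ be the weight of source $r$ in the current table of $v$, or $0$
if it has no record there. Then
$\mu_v(r)W_r-1/\varepsilon\le z_v(r)\le\mu_v(r)W_r$.
\end{lemma}

\begin{proof}
For a new source the error $\mu_v(r)W_r-z_v(r)$ lies in $[0,1)$. For an old
source, a sampled insertion averages two errors, multiplies the result by
$1-\varepsilon$, and adds a rounding error in $[0,1)$. Since
$(1-\varepsilon)/\varepsilon+1=1/\varepsilon$, the error stays in
$[0,1/\varepsilon]$.
\end{proof}

Let $H$ denote Shannon entropy, with natural logarithms. The potential of a
node $v$ has two components. Its \emph{entropy potential} is
$4\lambda^{15}(\lambda-H(\mu_v))$, and its \emph{white potential} is
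$\lambda^8w_v$. We let $\Phi_i$ be the sum of both components over all nodes
after $x_i$. The colors, the distributions and the potential appear only in
the analysis.

The two components pay for the two ways in which the test in \op{Insert} can
fail. The leaders may have different sources. This is likely only if $\mu_u$
and $\mu_v$ are far apart, and then sampling the edge releases entropy
potential. Or a leader may be white, so that it is dead or will die. This
requires a large white weight, and sampling a black edge destroys an
$\varepsilon$ fraction of the white weight at its ends. Black edges move white
weight around but in expectation do not create it.

\subsection{Global loss}\label{s:loss}

\begin{lemma}
$\Phi_s\ge\Phi_0$.
\end{lemma}

\begin{proof}
There are no nodes at the start, so $\Phi_0=0$. With at most $2^\lambda$
sources we always have $H(\mu_v)\le\lambda$. Both components of the potential
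are therefore nonnegative.
\end{proof}

\subsection{Make-node and Delete}

\begin{lemma}
If $x_i$ is a \op{Make-Node}, then $a_i+\Phi_i-\Phi_{i-1}=4\lambda^{16}$. If
$x_i$ is a \op{Delete}, then $a_i+\Phi_i-\Phi_{i-1}=0$.
\end{lemma}

\begin{proof}
In both cases $a_i=0$. A new node has entropy $0$ and one black record. A
deletion changes no distribution, weight or color. The edges that it wakes are
counted in the actual costs of their insertions.
\end{proof}

\subsection{Insert}\label{s:insert}

Suppose $x_i$ inserts $e=uv$. The quantities $\mu_u,\mu_v,w_u,w_v$ refer to
the moment before the insertion, and $\Delta=\|\mu_u-\mu_v\|_1$. The potential
changes only if $e$ is sampled, and then only at $u$ and $v$. This event has
probability $\lambda^{-11}$ and is independent of the past.

\begin{lemma}\label{l:entropy}
Whatever the color of $e$, the expected change in entropy potential is at most
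$8\lambda^{-2}-\lambda^4\,\E\Delta^2$.
\end{lemma}

\begin{proof}
Let $\nu=(\mu_u+\mu_v)/2$. Pinsker's inequality states that
$\mathrm{KL}(\mu\,\|\,\nu)\ge\frac12\|\mu-\nu\|_1^2$. It gives
\[
2H(\nu)-H(\mu_u)-H(\mu_v)
=\mathrm{KL}(\mu_u\,\|\,\nu)+\mathrm{KL}(\mu_v\,\|\,\nu)\ge\Delta^2/4 .
\]
By concavity, the distribution $(1-\varepsilon)\nu+\varepsilon\delta_e$ has
entropy at least $(1-\varepsilon)H(\nu)\ge H(\nu)-\lambda^{-6}$. So if $e$ is
sampled, the sum of the two entropies grows by at least
$\Delta^2/4-2\lambda^{-6}$. Multiplying by
$-4\lambda^{15}\cdot\lambda^{-11}$ and taking expectations proves the lemma.
\end{proof}

\begin{lemma}
If $e$ is black, then $\E[a_i+\Phi_i-\Phi_{i-1}]\le13\lambda^{-2}$.
\end{lemma}

\begin{proof}
We bound the three contributions separately.

\begin{description}
\item[Actual cost:] at most
$5\lambda^{-2}+\lambda^4\,\E\Delta^2+\lambda^{-10}\,\E[w_u+w_v]$.

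Suppose that $e$ is not sampled, that $u$ and $v$ have leaders with the same
source, and that both leaders are black. Then $e$ goes to sleep and is never
woken. So $a_i=1$ requires one of these three conditions to fail.

The first fails with probability $\lambda^{-11}\le\lambda^{-2}$. By
Lemma~\ref{l:agree} below, the second fails with probability at most
$\lambda\,\E\Delta+3\lambda^{-2}$. Here
$\lambda\Delta\le\lambda^{-2}+\lambda^4\Delta^2$, as one sees by considering
whether $\Delta\le\lambda^{-3}$. Finally, a white leader has weight at least
$T$, so one exists with probability at most $\E[w_u+w_v]/T$.

\item[Change in entropy potential:] at most
$8\lambda^{-2}-\lambda^4\,\E\Delta^2$, by Lemma~\ref{l:entropy}.

\item[Change in white potential:] at most $-\lambda^{-10}\,\E[w_u+w_v]$.

Condition on the past and on $e$ being sampled. As $e$ is black, the record
with source $e$ is black, and every other new record has the color of its
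parent. Take a source with weights $a$ at $u$ and $b$ at $v$. Let $\chi_u$ and
$\chi_v$ indicate whether the corresponding records exist and are white. This
source contributes to the new table an expected white weight of at most
\[
\frac{(1-\varepsilon)(a+b)}{2}\cdot\frac{a\chi_u+b\chi_v}{a+b}
=\frac{1-\varepsilon}{2}\,(a\chi_u+b\chi_v).
\]
Summing over the sources gives $(1-\varepsilon)(w_u+w_v)/2$. Two nodes point
to the new table, so the sum of their white weights falls by at least
$\varepsilon(w_u+w_v)$ in expectation. The bound follows from
$\lambda^{-11}\cdot\lambda^8\cdot\varepsilon=\lambda^{-10}$.
\end{description}

When the three bounds are added, the terms in $\Delta$ and in $w_u+w_v$ cancel
and $13\lambda^{-2}$ remains.
\end{proof}

\begin{lemma}
If $e$ is white, then $\E[a_i+\Phi_i-\Phi_{i-1}]\le5\lambda^9$.
\end{lemma}

\begin{proof}
The contributions are now as follows.

\begin{description}
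\item[Actual cost:] at most $1$.
\item[Change in entropy potential:] at most $8\lambda^{-2}\le1$, by
Lemma~\ref{l:entropy}.
\item[Change in white potential:] at most $4\lambda^9$.

Condition on which edges are sampled, with $e$ among them, and let $\mu$ be
the new distribution at $u$ and $v$. By Lemma~\ref{l:round}, the new table has
total weight at most $\sum_r\mu(r)W_r$. The conditioning fixes $\mu$ and does
not affect the $W_r$, and
\[
\E W_r=A\sum_{j=1}^K\frac1j\le A(1+\ln K)\le2\lambda^{12}.
\]
The two nodes thus gain an expected white weight of at most $4\lambda^{12}$.
This is multiplied by $\lambda^{-11}\cdot\lambda^8$.
\end{description}

The sum is at most $4\lambda^9+2\le5\lambda^9$.
\end{proof}

\subsection{Agreement of leaders}\label{s:agree}

We now prove the estimate that was postponed in Section~\ref{s:insert}.

\begin{lemma}\label{l:agree}
Fix a position in $X$ and two nodes $u,v$, and condition on which edges are
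sampled. With probability at least
$1-\lambda\|\mu_u-\mu_v\|_1-3\lambda^{-2}$, both nodes have leaders and these
have the same source.
\end{lemma}

\begin{proof}
The distributions are now fixed, and the $U_r$ are independent and uniform.
Let $\beta=\lambda^{-3}$, so that $T+1/\varepsilon=(1+\beta)T$. Since
$W_r=\lambda T/U_r$, Lemma~\ref{l:round} shows for $y\in\{u,v\}$ that
\begin{align*}
U_r\le\lambda\mu_y(r)/(1+\beta)&\quad\Longrightarrow\quad r\text{ is heavy at }y,\\
U_r>\lambda\mu_y(r)&\quad\Longrightarrow\quad r\text{ is not heavy at }y.
\end{align*}
It suffices that the two nodes have the same set of heavy sources and that
this set is not empty.

\paragraph{The sets differ.} Let $\ell_r$ and $h_r$ be the smaller and the
larger of $\mu_u(r)$ and $\mu_v(r)$. If $r$ is heavy at exactly one of the
nodes, then
\[
\lambda\ell_r/(1+\beta)<U_r\le\lambda h_r .
\]
This interval has length at most $\lambda(h_r-\ell_r)+\lambda\beta\ell_r$. The
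probability that $U_r$ falls in an interval exceeds its length by at most
$1/K$. Summing over at most $2^\lambda$ sources, the sets differ with
probability at most
\[
\lambda\|\mu_u-\mu_v\|_1+\lambda^{-2}+2^{-\lambda}.
\]

\paragraph{The set at $u$ is empty.} The events $U_r\le\lambda\mu_u(r)/2$ are
independent, and each of them makes its source heavy at $u$. If
$\lambda\mu_u(r)/2\ge1$ for some $r$, that event is certain. Otherwise their
probabilities add up to at least $\lambda/2-2^\lambda/K\ge\lambda/2-1$. So
none of them occurs with probability at most $e^{1-\lambda/2}$.

\medskip
For $\lambda\ge16$, both $2^{-\lambda}$ and $e^{1-\lambda/2}$ are at most
$\lambda^{-2}$.
\end{proof}

\subsection{Running time of the filter}\label{s:time}

\begin{proof}[Proof of Theorem~\ref{t:filter}]
By Lemma~\ref{l:method}, the expected number of edges that are ever active is
at most
\[
4N\lambda^{16}+13M\lambda^{-2}+5D\lambda^9 .
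\]
Each of them enters and leaves the base at most once. The expected time spent
in the base is therefore $O(N\lambda^{18}+M+D\lambda^{11})$.

It remains to account for the tables. By Lemma~\ref{l:round}, source $r$ has a
record at $v$ only if $U_r\le A\mu_v(r)$. Given the sampled edges, this has
probability at most $A\mu_v(r)$. At each position in $X$, the table of a given
node thus has expected length at most $A$.

A sampled insertion merges two sorted lists, in expected time $O(1)$ per
record. The choice of a parent is made exactly, by rejection sampling. An
insertion is sampled with probability $1/A$, independently of the two lists.
It therefore spends $O(1)$ expected time on tables and creates $O(1)$ records
in expectation.

A record is scanned at most once when the edge that made its table is deleted,
and at most once when its parent dies. It dies at most once, and an edge is
woken at most once. All work outside the base thus takes $O(N+M)$ expected
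time.
\end{proof}

\subsection{Running time of the whole structure}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Correctness follows from Lemmas~\ref{l:correct} and~\ref{l:pieces}. For the
time bound, suppose first that $m,d\le2n^2$.

\paragraph{Operations on the filter.} There are $2m$ ports. When Case~4 makes
a piece full, at least $B$ ports enter a full piece for the first time. They
remain in full pieces from then on, so this happens at most $2m/B$ times. Each
insertion into $G$ causes $O(1)$ insertions into $\Gamma$.

A shattered piece has fewer than $2B$ ports, each of degree at most three, so
$|\mathcal Q|<6B$. Shattering therefore makes $O(B)$ nodes and handles
$O(B^2)$ ports and edges, which are found by scanning these pieces. In total,
\[
N=O(m/B+Bd),\qquad M=O(m+B^2d),\qquad D=O(B^2d).
\]
In particular $N+M\le Cn^2\lambda^{36}$ for an absolute constant $C$. Choose a
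constant $\lambda_0\ge16$ such that $C\lambda^{36}\le2^{\lambda/3}$ for all
$\lambda\ge\lambda_0$. Let $\lambda$ be the least power of two that is at
least $\max(\lambda_0,3\log_2n)$. Then $N+M\le2^\lambda$.

The pieces are updated deterministically and without querying the filter, so
the filter receives a fixed sequence. By Theorem~\ref{t:filter} and
$B=\lambda^{18}$, its expected time is $O(m+d\lambda^{47})$.

\paragraph{Finding pieces.} Each piece is a union--find set whose root stores
its size, port list, anchor, node and host. Each port points to an element of
that set. Consider a port that is not the first of its vertex. If its
predecessor lies in a piece that is not full, it joins that piece at once and
simply shares the element of its predecessor. Every other new port gets a new
element, and so does each port of a shattered piece.

Each remaining merge calls for a union and reduces the number of free pieces
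that contain a first port. That number rises only when a first port is
created, so there are at most $n$ unions. Insertions perform $O(m)$ finds, for
a total time of $O(n+m\,\alpha(m+n,n))$.

Deletions and queries perform their finds without path compression. A set has
fewer than $2B$ elements, so such a find takes $O(\log\lambda)$ time. A
deletion thus spends $O(B^2\log\lambda)$ time outside the filter. A query
makes two finds and at most one query to the base, and takes
$O(\log n/\log\log n)$ time.

\paragraph{Longer sequences.} After every $n^2$ updates, start afresh and
insert again the fewer than $n^2$ edges that are present, redirecting their
handles. Each of the resulting phases satisfies the assumption above. Apart
from $O(\lambda^{47})$ per deletion, a phase takes $O(n^2)$ expected time,
because $\alpha(f+n,n)=O(1)$ for $f\ge n\log n$. If there is more than one
phase, there are $O((m+d)/n^2)=O(m/n^2)$ of them, and these terms add up to
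$O(m)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKLPRT} A.~Aamand, A.~Karczmarz, J.~{\L}\c{a}cki, N.~Parotsidis,
P.~M.~R. Rasmussen, and M.~Thorup. Optimal decremental connectivity in
non-sparse graphs. ICALP 2023. arXiv:2111.09376.

\bibitem{BGPS} S.~Boyd, A.~Ghosh, B.~Prabhakar, and D.~Shah. Randomized gossip
algorithms. \emph{IEEE Trans. Inf. Theory} 52(6), 2006.

\bibitem{B} A.~Z. Broder. On the resemblance and containment of documents.
\emph{Compression and Complexity of Sequences}, 1997.

\bibitem{DLT} N.~Duffield, C.~Lund, and M.~Thorup. Priority sampling for
estimation of arbitrary subset sums. \emph{J. ACM} 54(6), 2007.

\bibitem{F} G.~N. Frederickson. Data structures for on-line updating of
minimum spanning trees, with applications. \emph{SIAM J. Comput.} 14(4), 1985.

\bibitem{GT} H.~N. Gabow and R.~E. Tarjan. A linear-time algorithm for a
special case of disjoint set union. \emph{J. Comput. Syst. Sci.} 30(2), 1985.

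\bibitem{HK} M.~R. Henzinger and V.~King. Randomized fully dynamic graph
algorithms with polylogarithmic time per operation. \emph{J. ACM} 46(4), 1999.

\bibitem{HLT} J.~Holm, K.~de~Lichtenberg, and M.~Thorup. Poly-logarithmic
deterministic fully-dynamic algorithms for connectivity, minimum spanning
tree, 2-edge, and biconnectivity. \emph{J. ACM} 48(4), 2001.

\bibitem{HHKPT} S.-E. Huang, D.~Huang, T.~Kopelowitz, S.~Pettie, and
M.~Thorup. Fully dynamic connectivity in $O(\log n(\log\log n)^2)$ amortized
expected time. \emph{TheoretiCS} 2, article 6, 2023. arXiv:1609.05867.

\bibitem{I} J.~Iacono. Improved upper bounds for pairing heaps. arXiv, 2011.
Preliminary version in SWAT 2000.

\bibitem{KKM} B.~M. Kapron, V.~King, and B.~Mountjoy. Dynamic graph
connectivity in polylogarithmic worst case time. SODA 2013.

\bibitem{KKOV} R.~Khandekar, S.~Khot, L.~Orecchia, and N.~K. Vishnoi. On a
cut-matching game for the sparsest cut problem. Technical report, UC Berkeley,
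2007.

\bibitem{MPY} S.~Meierhans, M.~Probst Gutenberg, and Y.-C. Yeh. Dynamic
connectivity, minimum spanning tree, and 2-edge connectivity with
polylogarithmic worst-case update time. arXiv:2610.00491, 2026.

\bibitem{PD} M.~P\v{a}tra\c{s}cu and E.~D. Demaine. Logarithmic lower bounds
in the cell-probe model. \emph{SIAM J. Comput.} 35(4), 2006.

\bibitem{PT} M.~P\v{a}tra\c{s}cu and M.~Thorup. Don't rush into a union: take
time to find your roots. STOC 2011. arXiv:1102.1783.

\bibitem{ST} C.~Sinnamon and R.~E. Tarjan. Efficiency of self-adjusting heaps.
arXiv:2307.02772, 2023.

\bibitem{T75} R.~E. Tarjan. Efficiency of a good but not linear set union
algorithm. \emph{J. ACM} 22(2), 1975.

\bibitem{T99} M.~Thorup. Decremental dynamic connectivity.
\emph{J. Algorithms} 33(2), 1999.

\bibitem{WN} C.~Wulff-Nilsen. Faster deterministic fully-dynamic graph
connectivity. SODA 2013. arXiv:1209.5608.

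\end{thebibliography}

\end{document}
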